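# On the torsion cohomology of simply connected threefolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X$ be a smooth complex projective variety. A torsion class in $H^{2c}(X,\mathbb Z)$ is a Hodge class. It is algebraic when $c=1$, but not in general, as Atiyah and Hirzebruch discovered [A-H]. Soulé and Voisin gave counterexamples of dimension 5 [S-V]. Benoist and Ottem reached the minimal dimension, 3, with the product of an Enriques surface and a very general curve [B-O], and Diaz found other threefolds, defined over number fields [D]. None of these threefolds is simply connected. Can a simply connected threefold carry a non-algebraic torsion class? This is Question 0.2 of [D].

We will show that it can. *For every finite abelian group $A$ there is a simply connected smooth projective threefold $X$, defined over $\mathbb Q$, such that $H^4(X,\mathbb Z)\cong\mathbb Z\oplus A$ and no nonzero element of $A$ is algebraic* (Corollary 6.2).

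This comes from a general statement (Theorem 5.1). *Let $W$ be any smooth complex projective variety and $N$ any positive integer. On a very general hypersurface of $W$ of sufficiently divisible degree, every subvariety of positive dimension has its class divisible by $N$ in $H_*(W,\mathbb Z)$.* For curves on hypersurfaces of $\mathbb P^4$ this is Kollár's theorem [K]; see [P] for more precise results in projective space.

Like Kollár, we degenerate to a non-normal hypersurface. His hypersurface is a generic projection, and its curves lift to the normalization only up to a factor 6 (see [S-V], §2). Generic projections are not available in an arbitrary $W$, and such a factor would hide the torsion classes of small order. We prove instead that *every finite cover of $W$ splits at all points, closed or not, of some ample hypersurface* (Theorem 4.1). The proof rests on the Artin–Schreier theorem and a compactness argument, and gives no explicit bound for the degree.

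Sections 2 to 4 are valid in any characteristic. This lets us obtain examples over $\mathbb Q$ by reduction modulo $p$, an idea due to Hassett and Tschinkel (see [CT-V], Remarque 5.9, and [T]).

## 2. Cycles modulo $N$

In §§2–4, $k$ is an algebraically closed field. Varieties and subvarieties are integral. A *cover* is a finite surjective morphism of varieties. We fix an integer $N\ge 1$ invertible in $k$ and put $\Lambda=\mathbb Z/N$. Cohomology with coefficients in $\Lambda$ is étale cohomology.

**(2.1)** A projective variety $Z$ of dimension $j$ has a trace isomorphism $\mathrm{Tr}_Z:H^{2j}(Z,\Lambda(j))\to\Lambda$. For a cover $g:Z'\to Z$ we have
$$\mathrm{Tr}_{Z'}\circ g^*=[k(Z'):k(Z)]\ \mathrm{Tr}_Z\ . \tag{2.a}$$
This is [SGA4], XVIII, 2.9, applied over a dense open subset where $g$ is flat.

Let $W$ be a smooth projective variety and $z=\sum n_iZ_i$ a cycle of dimension $j$ on $W$. For $a\in H^{2j}(W,\Lambda(j))$ we put
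$$(a\cdot z)=\sum n_i\,\mathrm{Tr}_{Z_i}(a_{|Z_i})\ .$$
We say that $z$ is *null modulo $N$* if $(a\cdot z)=0$ for all $a$.

Suppose $k=\mathbb C$. By the comparison theorem, $(a\cdot z)$ is the value of $a$ on the class $[z]\in H_{2j}(W,\mathbb Z)$. The map $H^{2j}(W,\Lambda)\to \mathrm{Hom}(H_{2j}(W,\mathbb Z),\Lambda)$ is surjective, and homomorphisms to $\Lambda$ separate the elements of a finite $\Lambda$-module. Therefore
$$z\ \text{ is null modulo }N\iff [z]\in N\cdot H_{2j}(W,\mathbb Z)\ . \tag{2.b}$$

The next two lemmas are known. The second is a special case of a theorem of Bhatt [B].

**Lemma 2.2.–** *Let $T$ be a connected noetherian scheme on which $N$ is invertible, and $g:\mathcal W\to T$ a smooth projective morphism with geometrically connected fibers. Let $\mathcal Z\subset\mathcal W$ be a closed subscheme, flat over $T$, with fibers of dimension $j$. For a geometric point $t$ of $T$, let $z_t$ be the $j$-dimensional cycle associated with $\mathcal Z_t$. If $z_t$ is null modulo $N$ for one $t$, it is so for all $t$.*

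*Proof* : Let $h:\mathcal Z\to T$ be the projection. Consider the composite map
$$R^{2j}g_*\Lambda(j)\longrightarrow R^{2j}h_*\Lambda(j)\longrightarrow\Lambda\ ,$$
where the second arrow is the trace of the flat morphism $h$ ([SGA4], XVIII, 2.9). The trace commutes with base change, so the stalk of this map at $t$ is $a\mapsto(a\cdot z_t)$. The sheaf $R^{2j}g_*\Lambda(j)$ is locally constant with finite stalks, because $g$ is smooth and proper. Since $T$ is connected, the map vanishes as soon as one of its stalks does. ∎

**(2.3)** Let $W$ be a normal variety, and fix an algebraic closure of $k(W)$. For each finite subextension $L$ we denote by $W_L\to W$ the normalization of $W$ in $L$; it is a cover. We put $W^+=\varprojlim W_L$.

**Lemma 2.4.–** *There is a cover $f:V\to W$ such that $f^*:H^i(W,\Lambda)\to H^i(V,\Lambda)$ is zero for all $i>0$.*

*Proof* : The local rings of $W^+$ are integrally closed in an algebraically closed field. Every monic polynomial over such a ring is a product of linear factors, so these rings are strictly henselian. Hence the étale cohomology of $W^+$ with coefficients in $\Lambda$ equals its Zariski cohomology. The latter vanishes in positive degrees, since a constant sheaf on an irreducible space is flasque.

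Thus $\varinjlim H^i(W_L,\Lambda)=0$ for $i>0$. The group $\bigoplus_i H^i(W,\Lambda)$ is finite, so we can take $V=W_L$ with $L$ large. ∎

## 3. Points of small degree on a cover

**(3.1)** Let $f:V\to W$ be a cover, and $x$ a point of $W$, not necessarily closed. We say that $f$ *splits at* $x$ if there is a point $v$ above $x$ such that the residue extension $\kappa(v)/\kappa(x)$ is purely inseparable. In characteristic 0 this means $\kappa(v)=\kappa(x)$.

Write $K^{\rm pf}$ for the perfect closure of a field $K$. Then $f$ splits at $x$ if and only if the morphism $\mathrm{Spec}\,\kappa(x)^{\rm pf}\to W$ lifts to $V$. Recall also that the separable degree of a finite extension $E/K$ is $[E:K]_s=[E^{\rm pf}:K^{\rm pf}]$.

**Proposition 3.2.–** *Let $f:V\to W$ be a cover of a normal variety, and let $r\ge1$. There is a cover $\pi:Y\to W$ with the following property: if a point $y\in Y$ satisfies $[\kappa(y):\kappa(\pi(y))]_s\le r$, then $f$ splits at $\pi(y)$.*

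*Proof* : We look for $Y$ among the $W_L$. If $W_L$ has the required property, so has $W_{L'}$ for every $L'\supset L$. Using a finite affine covering of $W$, we may therefore assume $W=\mathrm{Spec}\,R$. Write $W^+=\mathrm{Spec}\,R^+$ and $V=\mathrm{Spec}\,B$, and choose an embedding of $R$-algebras $B\subset R^+$.

Suppose that no $L$ is suitable. For each $L$ choose a point $y_L\in W_L$, with image $x_L\in W$, which violates the property. Put
$$K_L=\kappa(x_L)^{\rm pf}\ \subset\ E_L=\kappa(y_L)^{\rm pf}\ .$$
Then $[E_L:K_L]\le r$, and there is no homomorphism of $R$-algebras $B\to K_L$.

The fields $L$ form a directed set. Choose an ultrafilter on this set containing all the subsets $\{L\mid L\supset L_0\}$. Let $K\subset E$ be the ultraproducts of the $K_L$ and of the $E_L$. The field $K$ is perfect. Any $r+1$ elements of $E$ are linearly dependent over $K$, so $[E:K]\le r$.

An element $b$ of $R^+$ is a regular function on $W_L$ for all large $L$, and the family of its values $b(y_L)$ defines an element of $E$. We obtain a ring homomorphism
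$$\varphi:R^+\longrightarrow E\ ,\qquad\text{with }\ \varphi(R)\subset K\ .$$
The Proposition will follow from:

**Lemma 3.3.–** *The image of $\varphi$ is contained in $K$.*

*Proof of the lemma* : Let $\Omega\subset E$ be the fraction field of $\varphi(R^+)$. Every monic polynomial over $R^+$ is a product of linear factors, so the same holds over $\varphi(R^+)$. It follows that $\Omega$ is algebraically closed.

Put $\Omega_0=\Omega\cap K$. This field is perfect, being the intersection of two perfect subfields of $E$. It contains $\varphi(R)$, so $\Omega$ is algebraic over it.

Let $\omega\in\Omega$, and let $P$ be its minimal polynomial over $K$; we have $\deg P\le r$. The polynomial $P$ divides the minimal polynomial of $\omega$ over $\Omega_0$, which splits in $\Omega$. Hence the coefficients of $P$ lie in $\Omega\cap K=\Omega_0$. So every element of $\Omega$ has degree at most $r$ over $\Omega_0$. The extension $\Omega/\Omega_0$ is separable, and the primitive element theorem gives $[\Omega:\Omega_0]\le r$.

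By the Artin–Schreier theorem ([L], ch. VI, Cor. 9.3), an algebraically closed field which is finite over a subfield is generated over it by $\sqrt{-1}$. But $\Omega_0$ contains the algebraically closed field $k$. Therefore $\Omega=\Omega_0\subset K$. ∎

We now finish the proof of the Proposition. Write $B=R[T_1,\dots,T_s]/(P_1,\dots,P_t)$. By the lemma, $\varphi$ restricts to a homomorphism of $R$-algebras $B\to K$, so the system $P_1=\dots=P_t=0$ has a solution in $K$. This system is finite, hence it has a solution in $K_L$ for all $L$ in some member of the ultrafilter. This contradicts the choice of the points $y_L$. ∎

## 4. Hypersurfaces which split a cover

In this section $W$ is a smooth projective variety over $k$, of dimension $m\ge 1$, and $H$ is an ample divisor class on $W$.

**Theorem 4.1.–** *Let $f:V\to W$ be a cover. There are an integer $d_0>0$ and a divisor $X_0\in|d_0H|$ such that $f$ splits at every point of $X_0$.*

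*Proof* : Let $\pi:Y\to W$ be the cover given by Proposition 3.2 for $r=m$, and let $e$ be its degree. Since $\pi^*H$ is ample, there is an integer $a>0$ such that $M=\pi^*\mathcal O_W(aH)$ is the $m$-th power of a very ample line bundle. Then any $m+1$ distinct closed points of $Y$ impose independent conditions on $\Gamma=H^0(Y,M)$.

Let $C$ be the open subset of $Y\times_W\dots\times_WY$ ($m+1$ factors) formed by the sequences of pairwise distinct points. It is quasi-finite over $W$, so $\dim C\le m$. The set
$$I=\{(y_0,\dots,y_m;s)\in C\times\Gamma\ \mid\ s(y_0)=\dots=s(y_m)=0\}$$
is a vector bundle of rank $\dim\Gamma-m-1$ over $C$. Thus $\dim I<\dim\Gamma$, and we can choose a nonzero section $s\in\Gamma$ outside the image of $I$. Its divisor $D$ meets each closed fiber of $\pi$ in at most $m$ points.

Put $X_0=\pi_*D$. This is an effective divisor with support $\pi(D)$, and it belongs to $|aeH|$ by the projection formula.

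Let $x$ be a point of $X_0$, and $y$ a point of $D$ above $x$. A general closed fiber of $\overline{\{y\}}\to\overline{\{x\}}$ consists of $[\kappa(y):\kappa(x)]_s$ points, all lying on $D$. So $[\kappa(y):\kappa(x)]_s\le m$, and $f$ splits at $x$ by the choice of $\pi$. ∎

**Corollary 4.2.–** *There are an integer $d_0>0$ and a divisor $X_0\in|d_0H|$ such that every subvariety of $X_0$ of positive dimension is null modulo $N$ in $W$.*

*Proof* : Apply the Theorem to the cover $f:V\to W$ of Lemma 2.4. Let $Z\subset X_0$ be a subvariety of dimension $j>0$. Since $f$ splits at the generic point of $Z$, there is a subvariety $Z'\subset V$ such that $f$ induces a purely inseparable cover $Z'\to Z$. Its degree $q$ is 1 or a power of the characteristic, hence is prime to $N$. For $a\in H^{2j}(W,\Lambda(j))$, formula (2.a) gives
$$q\,(a\cdot Z)=\mathrm{Tr}_{Z'}\bigl((f^*a)_{|Z'}\bigr)=0\ .$$
Therefore $(a\cdot Z)=0$. ∎

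**(4.3)** The property stated in the Corollary is preserved by sums of divisors, and in particular by taking multiples.

Suppose that $k$ is the algebraic closure of a finite field $\mathbb F$, and that $W$ and $H$ are defined over $\mathbb F$. The Galois conjugates of $X_0$ then have the same property, by transport of structure. An equation of $X_0$ has finitely many conjugates, and their product is defined over $\mathbb F$. So in this case $X_0$ can be taken to be the zero divisor of a section defined over $\mathbb F$.

## 5. Smooth hypersurfaces

From now on the base field is $\mathbb C$. Subvarieties are always complex subvarieties, even when the ambient variety is defined over a smaller field.

Let $W$ be a smooth projective variety of dimension $\ge 2$, let $H$ be an ample divisor class on $W$, and let $N\ge 1$. We consider the following property of a hypersurface $X\subset W$:

$(\mathrm P_N)$  *For every subvariety $Z\subset X$ of dimension $j>0$, the class $[Z]$ belongs to $N\cdot H_{2j}(W,\mathbb Z)$.*

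**Theorem 5.1.–** *Let $K$ be a subfield of $\mathbb C$ over which $W$ and $H$ are defined. There is an integer $d_0>0$ such that, for every positive multiple $d$ of $d_0$:*

*(i) A very general member of $|dH|$ is smooth and satisfies $(\mathrm P_N)$.*

*(ii) The smooth members of $|dH|$ which are defined over $K$ and satisfy $(\mathrm P_N)$ are Zariski dense in $|dH|$.*

*Proof* : It suffices to find an integer $d_0$ for each assertion separately. We may always replace $d_0$ by a multiple, so we assume that $d_0H$ is very ample. The smooth members then form a dense open subset of $|dH|$.

(i) Take $d_0$ as in Corollary 4.2, with $k=\mathbb C$. By (4.3), $|dH|$ has a member $X_0$ all of whose subvarieties of positive dimension are null modulo $N$.

The relative Hilbert scheme of the universal hypersurface over $|dH|$ has countably many irreducible components, each projective over $|dH|$. Choose $X$ outside the images of those components which do not map onto $|dH|$.

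Let $Z\subset X$ be a subvariety of dimension $j>0$. It defines a point of a component $T$ which maps onto $|dH|$. Some point of $T$ therefore parametrizes a subscheme of $X_0$, and the $j$-dimensional cycle of that subscheme is null modulo $N$. By Lemma 2.2, applied to the universal subscheme of $W\times T$, so is $Z$. We conclude by (2.b).

(ii) Choose a finitely generated subring $R$ of $K$, containing $1/N$, such that $W$ comes from a smooth projective $R$-scheme $\mathcal W$ with geometrically connected fibers, and $H$ comes from an ample line bundle $\mathcal H$ on $\mathcal W$. Let $\mathfrak m$ be a maximal ideal of $R$. The field $\mathbb F=R/\mathfrak m$ is finite, and its characteristic $p$ does not divide $N$.

Apply Corollary 4.2 and (4.3) to $\mathcal W_{\mathbb F}$. For a suitable $d_0$ and every positive multiple $d$ of $d_0$, we get a nonzero section $s_0\in H^0(\mathcal W_{\mathbb F},\mathcal H^{d})$, with divisor $X_0$, such that every subvariety of positive dimension of $X_0\otimes\overline{\mathbb F}$ is null modulo $N$. By Serre's vanishing theorem we may also assume $H^1(\mathcal W,\mathfrak m\mathcal H^d)=0$ for all these $d$. Then $s_0$ lifts to a section $s\in H^0(\mathcal W,\mathcal H^d)$.

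By flat base change, there are sections $t_1,\dots,t_l\in H^0(\mathcal W,\mathcal H^d)$ which form a basis of $H^0(W,\mathcal O_W(dH))$. The sections
$$s+p\,(n_1t_1+\dots+n_lt_l)\ ,\qquad n_i\in\mathbb Z\ ,$$
are defined over $K$, are Zariski dense in that vector space, and all reduce to $s_0$. Let $\mathcal X\subset\mathcal W$ be the zero scheme of one of them, whose complex fiber $X$ is a smooth hypersurface. It remains to show that $X$ satisfies $(\mathrm P_N)$.

Let $Z\subset X$ be a subvariety of dimension $j>0$. It defines a complex point of $\mathrm{Hilb}(\mathcal X/R)$. Let $T$ be the closure of the image of this point, with its reduced structure. The scheme $T$ is integral, and is proper and dominant over $\mathrm{Spec}\,R$. Hence it has a closed point above $\mathfrak m$.

This closed point has a finite residue field, so it gives a subscheme of $X_0\otimes\overline{\mathbb F}$. The $j$-dimensional cycle of that subscheme is null modulo $N$. By Lemma 2.2, applied to the universal subscheme of $\mathcal W\times_RT$, so is $Z$. We conclude again by (2.b). ∎

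**Corollary 5.2.–** *Let $X\subset W$ be a smooth ample hypersurface of dimension $n$ satisfying $(\mathrm P_N)$, and let $0<2j<n$.*

*(i) Every algebraic class in $H^{2n-2j}(X,\mathbb Z)$ is divisible by $N$.*

*(ii) If $N$ annihilates the torsion of $H_{2j}(W,\mathbb Z)$, no nonzero torsion class in $H^{2n-2j}(X,\mathbb Z)$ is algebraic.*

*Proof* : Poincaré duality and the Lefschetz theorem give isomorphisms
$$H^{2n-2j}(X,\mathbb Z)\cong H_{2j}(X,\mathbb Z)\cong H_{2j}(W,\mathbb Z)\ ,$$
compatible with cycle classes. This proves (i). If a torsion class $\alpha$ is algebraic, we have $\alpha=N\beta$ by (i). Then $\beta$ is a torsion class too, so $\alpha=0$ under the hypothesis of (ii). ∎

## 6. Simply connected threefolds

We still need a simply connected variety $W$ with prescribed torsion in $H_2$. We use the Godeaux–Serre construction, in the form for reductive groups due to Ekedahl [E]. We give the details in order to keep track of the field of definition.

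**Lemma 6.1.–** *Let $A$ be a finite abelian group. There is a simply connected smooth projective fourfold $W$, defined over $\mathbb Q$, with $H_2(W,\mathbb Z)\cong\mathbb Z\oplus A$.*

*Proof* : Write $A=\bigoplus_i\mathbb Z/n_i$ with $n_i\ge2$, and put $G=\prod_i\mathrm{PGL}_{n_i}$. Fix an integer $r>\dim G+4$. Let $G$ act on
$$E=\Bigl(\bigoplus_i \mathrm M_{n_i}(\mathbb C)^{r}\Bigr)\oplus\mathbb C^r$$
by conjugation on the matrices and trivially on the last factor, and let $\mathbb C^*$ act by homotheties. The quotient $Q=\mathrm{Proj}\,\mathbb C[E]^G$ is a projective variety.

Let $E^\circ\subset E$ be the open subset where each $r$-tuple of matrices acts irreducibly on $\mathbb C^{n_i}$ and the last component is nonzero. By Schur's lemma, $G\times\mathbb C^*$ acts freely on $E^\circ$. The orbit of a tuple of matrices is closed if and only if the tuple is semisimple [A]. In particular the points of $E^\circ$ are stable. So the image of $E^\circ$ is a smooth open subset $U$ of $Q$, and $E^\circ\to U$ is a principal $(G\times\mathbb C^*)$-bundle. All these objects are defined over $\mathbb Q$.

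The $r$-tuples of $n\times n$ matrices which preserve some subspace of dimension $a$, with $0<a<n$, form a subset of codimension at least $(r-1)a(n-a)$. Hence $E\smallsetminus E^\circ$ has codimension at least $r-1\ge 2$, and $\pi_1(E^\circ)=\pi_2(E^\circ)=0$. The homotopy exact sequence gives
$$\pi_1(U)=0\ ,\qquad \pi_2(U)\cong\pi_1(G\times\mathbb C^*)\cong\mathbb Z\oplus A\ .$$

A point of $Q\smallsetminus U$ comes from a closed orbit outside $E^\circ$. On such an orbit, either the last component is zero, or one of the tuples is conjugate to a block diagonal tuple with two blocks. So the orbit meets one of finitely many linear subspaces of $E$ of codimension at least $r$. Therefore $\dim(Q\smallsetminus U)\le\dim E-r-1$. Since $\dim Q=\dim E-\dim G-1$, the codimension of $Q\smallsetminus U$ in $Q$ is greater than 4.

Embed $Q$ in a projective space over $\mathbb Q$, and let $W$ be a general linear section of dimension 4, defined over $\mathbb Q$. It is contained in $U$, and it is smooth by Bertini's theorem. By the Lefschetz theorem for smooth quasi-projective varieties ([G-M], II.1.2), the map $\pi_i(W)\to\pi_i(U)$ is bijective for $i\le3$. The lemma now follows from the Hurewicz theorem. ∎

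**Corollary 6.2.–** *Let $A$ be a finite abelian group. There is a simply connected smooth projective threefold $X$, defined over $\mathbb Q$, such that $H^4(X,\mathbb Z)\cong\mathbb Z\oplus A$ and no nonzero torsion class of $H^4(X,\mathbb Z)$ is algebraic.*

*Proof* : Let $W$ be as in the lemma, $H$ a hyperplane section, and $N$ the order of $A$. Theorem 5.1 (ii) provides a smooth ample hypersurface $X\subset W$, defined over $\mathbb Q$, which satisfies $(\mathrm P_N)$. By the Lefschetz theorem $X$ is simply connected, and
$$H^4(X,\mathbb Z)\cong H_2(X,\mathbb Z)\cong H_2(W,\mathbb Z)\cong\mathbb Z\oplus A\ .$$
The last assertion is Corollary 5.2 (ii), with $n=3$ and $j=1$. ∎

The same argument shows that the fundamental group imposes no restriction at all, in any dimension or degree where non-algebraic torsion can occur.

**Corollary 6.3.–** *Let $\Pi$ be the fundamental group of a smooth complex projective variety, and let $A$ be a finite abelian group. Let $n\ge3$ and $2\le c\le n-1$. There is a smooth projective variety $X'$ of dimension $n$, with $\pi_1(X')\cong\Pi$, such that $H^{2c}(X',\mathbb Z)$ contains a subgroup isomorphic to $A$ with no nonzero algebraic element.*

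*Proof* : Let $S$ be a smooth projective variety with fundamental group $\Pi$, and let $W$ be as in Lemma 6.1. Let $W'$ be a smooth linear section of dimension 4 of $W\times S$. Then $\pi_1(W')\cong\Pi$, and $H_2(W',\mathbb Z)$ contains $A$.

Take for $N$ the order of the torsion subgroup of $H_2(W',\mathbb Z)$. Theorem 5.1 and Corollary 5.2 give a threefold $X\subset W'$, with $\pi_1(X)\cong\Pi$, such that $H^4(X,\mathbb Z)$ contains $A$ and no nonzero element of $A$ is algebraic.

Put $X'=X\times\mathbb P^{n-3}$. Let $\rho:X'\to X$ be the projection, and $h$ the pull-back of the hyperplane class. For $\alpha\in A$ put $\alpha'=\rho^*\alpha\cdot h^{c-2}\in H^{2c}(X',\mathbb Z)$. We have
$$\rho_*(\alpha'\cdot h^{n-1-c})=\alpha\ .$$
Hence the map $\alpha\mapsto\alpha'$ is injective, and $\alpha'$ is algebraic only if $\alpha=0$. ∎
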